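# Smooth wavelets that diagonalize the de Rham complex on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nested finite element de Rham complexes of arbitrary smoothness and order on Lipschitz polyhedra in any dimension. They carry locally supported biorthogonal wavelets in which the exterior derivative is diagonal. The wavelets satisfy essential boundary conditions and are Riesz bases in a prescribed range of Sobolev spaces. This yields divergence-free wavelet bases with no-slip conditions on every bounded Lipschitz domain. It also yields curl-curl conforming discretizations of the quad-curl problem with uniformly bounded condition numbers.

## 1. Introduction

This paper constructs smooth, locally supported bases that put the de Rham complex of a general domain into diagonal form, and applies them to the quad-curl and Stokes problems.

Both problems are governed by de Rham complexes with extra smoothness. For the quad-curl problem in two dimensions, the complex is

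$$H^1(\Omega)\xrightarrow{\ \nabla\ }H(\operatorname{curl}^2;\Omega)\xrightarrow{\ \nabla\times\ }H^1(\Omega).\tag{1.1}$$

Hu, Zhang and Zhang [17] discretized (1.1) with very few degrees of freedom (DOFs). On each element they wrote the middle space as gradients plus a complement that the curl maps bijectively onto the last space. Smooth elements and complexes are also available in three and more dimensions [1, 4, 16, 18, 21].

A fast solver needs such a splitting on all scales at once, since the energy norm treats the kernel of the differential and its complement differently [12, 14]. The strongest form of the splitting is a single basis, local and stable across scales, part of which spans the kernel.

Bases of this kind are known on product domains. Lemarié-Rieusset [20] constructed compactly supported divergence-free wavelets on $\mathbb R^n$. Urban [25] developed this approach for $H(\operatorname{div})$ and $H(\operatorname{curl})$. Boundary conditions were treated on the square by Kadri Harouna and Perrier [19] and on hypercubes by Stevenson [23]. On general triangulations there are scalar finite element wavelets [8], and in two dimensions one can take curls of $H^2$-stable bases [9]. Commuting subdivision schemes [26] and operator-adapted wavelets for forms [2] also exist, but they do not provide compactly supported Riesz bases in these norms. To our knowledge, no locally supported Riesz basis of the divergence-free fields in $H^1_0$ was known on a general three-dimensional polyhedron.

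Our main result, Theorem 5.1, gives biorthogonal families of differential forms $\psi_\lambda,\tilde\psi_\lambda$ of any prescribed smoothness. Both are supported in balls of radius comparable to a scale $h_\lambda$. Apart from finitely many closed forms that represent the cohomology, the wavelets come in pairs

$$d\psi_\lambda=h_\lambda^{-1}\psi_{\lambda'},\qquad d\psi_{\lambda'}=0 .$$

After scaling, the $\psi_\lambda$ are Riesz bases of Sobolev spaces with boundary conditions, and the $\tilde\psi_\lambda$ are Riesz bases of Sobolev spaces without them. The result has three consequences.

1. Divergence-free no-slip wavelet bases exist on every bounded Lipschitz domain in every dimension. On polyhedra they have arbitrarily high approximation order up to the boundary.
2. One basis serves all the smooth versions of the complex, including (1.1) and the Stokes complex.
3. The quad-curl and Stokes operators are preconditioned by a diagonal scaling, uniformly in the mesh size and the coefficients.

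As in the simplest elements of [17], our DOFs are derivatives at vertices and integrals over simplices. Such DOFs are nested under refinement, even when the shape functions are not. We make the shape functions nested by repeated interpolation with a large refinement ratio, and then treat the dual functions in the same way. We use Dupont's homotopy formula [10], commuting mollifiers [5, 11], the idea of stable completion and lifting [3, 24], and standard stability arguments [7, 22].

Section 2 fixes notation and recalls the homotopy formula. Section 3 builds the nested complexes, and Section 4 their projections. Section 5 constructs the wavelets and proves their stability. Section 6 treats the Stokes and quad-curl problems, and Section 7 concludes.

## 2. Preliminaries

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain that lies locally on one side of a Lipschitz graph. It is a polyhedron until Section 5.3. We write $(\cdot,\cdot)$ for the $L^2$ product of forms, $\|\cdot\|_s$ for the $H^s$ norm, and $d^*$ for the formal adjoint of $d$. The supremum on $D$ of the derivatives of order $i$ is $|u|_{i,D}$. The $k$-forms with polynomial coefficients of degree at most $\ell$ form $P_\ell\Lambda^k$.

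The space $H_0(d)$ consists of the $L^2$ forms whose extension by zero has exterior derivative in $L^2(\mathbb R^n)$. It contains every $C^1$ form on $\bar\Omega$ with zero pullback to $\partial\Omega$, and $C_c^\infty(\Omega)$ is dense in it. By [11, Section 2], there are a smooth vector field $\xi$ and $t_0>0$ such that the maps

$$\Phi_{y,t}(x)=x+t(\xi(x)+y),\qquad |y|\le1,\quad 0<t\le t_0,\tag{2.1}$$

are diffeomorphisms and satisfy $\Phi_{y,t}(x)\notin\bar\Omega$ whenever $x\notin\Omega$.

**Boundary conditions.** Fix integers $m\ge1$ and $0\le b_0\le b_1\le\dots\le b_n\le m$. A form *vanishes to order $\beta$* on a facet or hyperplane $\Gamma$ if its pullback to $\Gamma$ is zero and all derivatives of its coefficients of order less than $\beta$ vanish on $\Gamma$. Order $0$ is thus the usual tangential condition.

A $k$-form $u$ is *admissible on $\Gamma$* if $u$ vanishes there to order $b_k$ and $du$ to order $b_{k+1}$. It is *admissible* if this holds on every boundary facet. For an integer $s\ge0$, let $H^s_b$ consist of the $H^s$ forms that satisfy those conditions which involve only derivatives of $u$ of order less than $s$. Thus $H^0_b=L^2$, and $H^s_b=H^s_0$ for $s\le b_k$.

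**Meshes.** Fix a triangulation of $\Omega$ and subdivide each simplex into $N^n$ simplices by Freudenthal's rule [13]. The resulting meshes are conforming, and they are nested when one value of $N$ divides the other. Their simplices are translates of finitely many shapes scaled by $h=1/N$. Hence patches with a fixed number of layers have finitely many shapes, including the positions of their boundary facets.

Any two points $x,y\in\bar\Omega$ are joined in $\bar\Omega$ by a path of length at most $C|x-y|$. Disjoint simplices are therefore at distance at least $ch$.

Let $\mathcal T_j$ be the mesh with $h_j=1/(N_0M^j)$, $j\ge0$. The integers $N_0$ and $M$ will be large. **In Sections 2–4, constants are independent of $j$, $N_0$ and $M$.** We order the vertices of each mesh and orient simplices accordingly.

**Smooth Whitney forms.** Let $\rho\ge0$ be a standard mollifier supported in the unit ball, and let $\Omega_v$ be the barycentric dual cell of a vertex $v$. For a small fixed $\epsilon$, put

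$$\varphi_v=\frac{\rho_{\epsilon h}*1_{\Omega_v}}{\rho_{\epsilon h}*1_{\Omega}}.$$

These functions form a smooth partition of unity on $\bar\Omega$, with $|\varphi_v|_{i,\Omega}\le C_ih^{-i}$. Each $\varphi_v$ vanishes near every simplex that does not contain $v$. In particular $\varphi_v=1$ near $v$.

For $\sigma=[v_0,\dots,v_l]$ and a cochain $c$, define

$$W_\sigma=l!\sum_{i=0}^l(-1)^i\varphi_{v_i}\,d\varphi_{v_0}\wedge\dots\wedge\widehat{d\varphi_{v_i}}\wedge\dots\wedge d\varphi_{v_l},\qquad Wc=\sum_\sigma c(\sigma)W_\sigma .$$

The form $W_\sigma$ vanishes near every simplex that does not contain $\sigma$. We write $d$ also for the coboundary. As for ordinary Whitney forms [27], $dWc=Wdc$, and Stokes' theorem then gives $\int_\sigma Wc=c(\sigma)$ by induction on the dimension.

**Poincaré operators.** For a $k$-form with $k\ge1$, let

$$\mathfrak p_vu(x)=\int_0^1t^{k-1}\iota_{x-v}\,u\big(v+t(x-v)\big)\,dt ,$$

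and let $\mathfrak p_v=0$ on functions. Then $d\mathfrak p_vu+\mathfrak p_vdu$ equals $u$ for $k\geq1$ and $u-u(v)$ for $k=0$. If $\Gamma$ is a facet or hyperplane containing $v$, then $\mathfrak p_v$ preserves vanishing to order $\beta$ on $\Gamma$.

Put $\mathfrak p_\sigma=\mathfrak p_{v_l}\cdots\mathfrak p_{v_0}$ and $\mathfrak p_\emptyset=I$. The operator $\mathfrak p_\sigma$ acts on forms defined on the star of $\sigma$. For a family $u=(u_\sigma)$ of $C^1$ $k$-forms on these stars, set

$$Hu=\sum_\sigma(-1)^{\dim\sigma}\,W_\sigma\wedge\mathfrak p_\sigma u_\sigma .$$

A single form is identified with the family of its restrictions. Part (a) of the next lemma is Dupont's formula.

**Lemma 2.1.**

(a) For a single form $u$ with cochain $c(\sigma)=\int_\sigma u$, we have $u=Wc+dHu+Hdu$.

(b) For any family, $\int_\tau Hu=0$ on every $(k-1)$-simplex $\tau$.

(c) Let $\Gamma$ be a boundary facet. If $u_\sigma$ vanishes to order $\beta$ on $\Gamma$ for all $\sigma\subset\Gamma$, then so do $Hu$ and $dHu+Hdu$.

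*Proof.* Let $l=\dim\sigma$. Moving $d$ through the factors of $\mathfrak p_\sigma$ gives

$$d\mathfrak p_\sigma u+(-1)^l\mathfrak p_\sigma du=\sum_{i=0}^l(-1)^{l-i}\mathfrak p_{\sigma\setminus v_i}u-\int_\sigma u ,$$

where the integral is zero unless $k=l$. Here we used that $(\mathfrak p_{v_{l-1}}\cdots\mathfrak p_{v_0}u)(v_l)=\int_\sigma u$ for an $l$-form. Hence

$$dHu+Hdu=\sum_\sigma\Big[(-1)^l\,dW_\sigma\wedge\mathfrak p_\sigma u_\sigma+W_\sigma\wedge\Big(\sum_{i}(-1)^{l-i}\mathfrak p_{\sigma\setminus v_i}u_\sigma-\int_\sigma u_\sigma\Big)\Big].\tag{2.2}$$

For a single form, the identity $dW=Wd$ cancels all terms containing a Poincaré operator. What remains is $\sum_v\varphi_vu-Wc$, which proves (a).

In (b), only simplices $\sigma\subset\tau$ contribute. For these, $\mathfrak p_\sigma$ commutes with pullback to $\tau$, and a $k$-form pulls back to zero on $\tau$.

In (c), only simplices $\sigma\subset\Gamma$ contribute near $\Gamma$. Every term of $Hu$ and of (2.2) then vanishes to order $\beta$. ∎

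## 3. Local spaces and nested complexes

### 3.1. Degrees of freedom

Put $\ell_k=m+n+1-k$. For a $k$-form $u$ of class $C^{\ell_k}$, we use the following DOFs on $\mathcal T_j$.

- **Vertex DOFs:** the Taylor polynomial $p_v$ of $u$ of degree $\ell_k$ at each vertex $v$, with $u(v)$ subtracted when $k=0$.
- **Simplex DOFs:** the integral $c(\sigma)=\int_\sigma u$ over each $k$-simplex $\sigma$.

Write $D_ju=(c,p)$ and $d(c,p)=(dc,(dp_v)_v)$. Then $D_jd=dD_j$. The DOFs on $\mathcal T_j$ are determined by those on any finer mesh. For data $a=(c,p)$ and an element $T$, let $|a|_T$ be the maximum of $h_j^{-k}|c(\sigma)|$ and $h_j^{|\alpha|}|\partial^\alpha p_v(v)|$ over $\sigma,v\subset T$ and all $\alpha$.

Let $Y_v^k\subset P_{\ell_k}\Lambda^k$ consist of the forms that are admissible on the hyperplanes of all boundary facets through $v$, and that vanish at $v$ if $k=0$. The admissible data form the complex

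$$X_j=C^\bullet(\mathcal T_j,\partial\Omega)\oplus\bigoplus_vY_v ,$$

where the first summand consists of the cochains vanishing on $\partial\Omega$. The map $D_j$ sends admissible forms into $X_j$.

If $p\in Y_v^k$ with $k\geq1$, then $\mathfrak p_vp$ and $d\mathfrak p_vp=p-\mathfrak p_vdp$ both vanish to order $b_k$ on these hyperplanes, because $b_{k+1}\ge b_k$. Since $b_k\ge b_{k-1}$, the operator $\mathfrak p_v$ maps $Y_v^k$ into $Y_v^{k-1}$. Thus $Y_v$ is exact, with $d\mathfrak p_v+\mathfrak p_vd=I$. It follows that $X_j$ has the cohomology $H^\bullet(\bar\Omega,\partial\Omega)$.

For arbitrary data, let $p_\sigma$ be the polynomial at the first vertex of $\sigma$, and define

$$F_j(c,p)=Wc+dHp+Hdp,\qquad I_j=F_jD_j .$$

**Lemma 3.1.** The map $F_j$ takes values in smooth forms, commutes with $d$, and satisfies $D_jF_j=I$. It maps $X_j$ to admissible forms. On an element $T$, the form $F_ja$ depends only on the data on $T$, and

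$$|F_ja|_{i,T}\le C_ih_j^{-i}|a|_T\qquad(i\ge0).$$

Moreover $I_j$ reproduces $P_{\ell_k}\Lambda^k$ on each element, and

$$|u-I_ju|_{i,T}\le Ch_j^{\ell_k+1-i}|u|_{\ell_k+1,T}\qquad(0\le i\le\ell_k+1).\tag{3.1}$$

*Proof.* Commutation, locality and the bound on $F_j$ follow from the definition and scaling. Near $v$ we have $Hp=\mathfrak p_vp_v$, so $F_j(c,p)$ equals $p_v$ there, plus $c(v)$ if $k=0$. Lemma 2.1(b) and Stokes' theorem give $\int_\sigma F_j(c,p)=c(\sigma)$. Hence $D_jF_j=I$.

For $a\in X_j$, the form $Wc$ vanishes near $\partial\Omega$. Lemma 2.1(c), applied to $p$ and to $dp$, then gives admissibility. Polynomial reproduction is Lemma 2.1(a), and (3.1) follows by subtracting a Taylor polynomial. ∎

### 3.2. Global finite element complexes

The ranges of the maps $F_j$ are not nested. The next lemma repairs this, and we will use it again for the dual functions.

**Lemma 3.2.** Suppose linear operators $A_j$ on $C^{\ell+1}(\bar D)$ satisfy

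$$|f-A_jf|_{i,D}\le C_0h_j^{\ell+1-i}|f|_{\ell+1,D}\qquad(0\le i\le\ell+1).$$

If $M\ge2(1+C_0)$, then $A_J\cdots A_{j+1}f$ converges in $C^\ell(\bar D)$ as $J\to\infty$. The limit $f_\infty$ satisfies

$$|f_\infty-f|_{i,D}\le2C_0M^{-1}h_j^{\ell+1-i}|f|_{\ell+1,D}\qquad(0\le i\le\ell).$$

*Proof.* Each operator increases $|\cdot|_{\ell+1,D}$ by a factor of at most $1+C_0$. For $i\le\ell$, the increment caused by $A_J$ is therefore at most

$$C_0\,h_j^{\ell+1-i}M^{-(J-j)}(1+C_0)^{J-j-1}|f|_{\ell+1,D}.$$

Sum over $J>j$. ∎

For large $M$ we may now define

$$E_ja=\lim_{J\to\infty}I_J\cdots I_{j+1}F_ja,\qquad V_j^k=E_jX_j^k,\qquad\Pi_j=E_jD_j .$$

**Theorem 3.1.** The spaces $V_j^k$ consist of admissible forms of class $C^{\ell_k}(\bar\Omega)$. They are nested in $j$ and form a complex in $k$. The map $E_j$ commutes with $d$ and satisfies $D_jE_j=I$. On an element $T$, the form $E_ja$ depends only on the data on $T$, and $\Pi_j$ reproduces $P_{\ell_k}\Lambda^k$. For $0\le i\le\ell_k$,

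$$|E_ja-F_ja|_{i,T}\le CM^{-1}h_j^{-i}|a|_T,\tag{3.2}$$

$$|u-\Pi_ju|_{i,T}\le Ch_j^{\ell_k+1-i}|u|_{\ell_k+1,T}.\tag{3.3}$$

*Proof.* Apply Lemma 3.2 and (3.1) on $\Omega$ and on $T$. This gives convergence in $C^{\ell_k}$ and (3.2).

Each $I_J$ with $J\geq j$ preserves admissibility, the DOFs on $\mathcal T_j$, and polynomials on $T$. It also commutes with $d$ and acts elementwise. All these properties pass to the limit, and (3.3) follows as before. Finally, $E_j=E_{j+1}D_{j+1}F_j$ gives $V_j\subset V_{j+1}$. ∎

## 4. Commuting projections

The interpolants $\Pi_j$ are not bounded in $L^2$ and do not preserve moments. We replace them by projections with both properties.

### 4.1. Projections on one level

Fix $j$, omit it from the notation, and dilate space so that $h_j=1$.

Call a linear map on $X$ *local* if its matrix entries are bounded and couple only DOFs within a bounded distance. Call a linear map $r$ from forms to $X$ *regular* if each coordinate of $ru$ is $(u,\eta)$ for a smooth form $\eta$. We require $\eta$ to be supported within a bounded distance of the corresponding simplex, with bounded derivatives of each order.

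A regular map followed by a local map is regular. If $r$ is regular, then $rE$ is local. We define the regular map $rd$ by replacing $\eta$ with $d^*\eta$, so that $(rd)u=r(du)$ on $H_0(d)$.

**Lemma 4.1.** If $N_0$ and $M$ are large, there are regular maps $r:L^2\Lambda^k\to X^k$ such that $rE=I$, $rd=dr$, and

$$(Eru,q)=(u,q)\qquad\text{for all }u\in L^2\Lambda^k,\ q\in P_{m+1}\Lambda^k .\tag{4.1}$$

*Proof.* **Step 1: a dual basis.** The map $a\mapsto Fa|_T$ is injective on the data of $T$, and only finitely many such maps occur up to translation. So it has a left inverse $\nu_T$ given by test forms in $C_c^\infty(T)$ with bounded derivatives.

By (3.2), $\nu_TE=I+O(1/M)$ on the data of $T$. For large $M$, replace $\nu_T$ by $(\nu_TE)^{-1}\nu_T$. Read each DOF from one element that contains it, and project locally onto $X$. This gives a regular map $\nu$ with $\nu E=I$.

**Step 2: a commuting left inverse.** Extend forms by zero outside the open set $\Omega$. For large $N_0$, the maps (2.1) are defined for $0\le t\le1$ in the dilated variables. Put

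$$Su=\int\rho(y)\,\Phi_{y,1}^*u\,dy,\qquad G_0u=-\int\rho(y)\int_0^1\iota_{\partial_t}\Phi_y^*u\,dt\,dy,$$

where $\Phi_y(t,x)=\Phi_{y,t}(x)$. The operator $S$ has a smooth kernel, maps $L^2$ into $C_c^\infty(\Omega)$, and commutes with $d$ on $H_0(d)$. The operator $G_0$ preserves $C_c^\infty(\Omega)$, and on that space

$$u-Su=dG_0u+G_0du .\tag{4.2}$$

Define a regular cochain map $r_0$ and a local map $B$ of degree $-1$ by

$$r_0u=\Big(\Big(\int_\sigma Su\Big)_\sigma,\ 0\Big),\qquad B(c,p)=\Big(\Big(\int_\sigma G_0E(c,p)\Big)_\sigma,\ (\mathfrak p_vp_v)_v\Big).$$

Both cochains vanish on $\partial\Omega$ by (2.1). We claim that

$$I-r_0E=dB+Bd\quad\text{on }X.\tag{4.3}$$

For the vertex components, this is $d\mathfrak p_v+\mathfrak p_vd=I$. For the cochain component, let $u=E(c,p)$ and $u_t=\int\rho(y)\Phi_{y,t}^*u\,dy\in C_c^\infty(\Omega)$. As $t\to0$, the forms $u_t$ and $du_t$ converge boundedly and pointwise to the zero extensions of $u$ and $du$.

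Integrate (4.2) for $u_t$ over $\sigma$, use Stokes' theorem, and let $t\to0$. We have $\int_\sigma u_t\to c(\sigma)$: either the relative interior of $\sigma$ lies in $\Omega$, or both sides vanish. This proves (4.3).

Consequently

$$r_1=r_0+dB\nu+B\nu d$$

is a regular cochain map with $r_1E=I$.

**Step 3: a map that preserves moments.** Let $q_1,\dots,q_R$ be a basis of $P_{m+1}\Lambda^k$, and let $K$ be a large number. If $N_0$ is large relative to $K$, every vertex $v$ lies within distance $CK$ of a ball $B(z,K)\subset\Omega$. Put

$$q_i^v=q_i\big((\cdot-z)/K\big),\qquad f_i^v=\rho\big((\cdot-z)/K\big)\,q_i^v .$$

By (3.3), the matrix $K^{-n}(\Pi f_i^v,q_l^v)$ differs from a fixed positive definite matrix by $O(1/K)$. Fix $K$ so that it has a bounded inverse. We obtain bounded data $e_i^v\in X$, supported near $v$, with $(Ee_i^v,q_l^v)=\delta_{il}$. The map

$$\mu u=\sum_{v,i}(u,\varphi_vq_i^v)\,e_i^v$$

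is regular. For $q\in P_{m+1}\Lambda^k$, it satisfies $(E\mu u,q)=\sum_v(u,\varphi_vq)=(u,q)$.

**Step 4: both properties together.** Let $u\in C_c^\infty(\Omega)$. The form $w=(S-Er_0)u$ has zero integral over every $k$-simplex, so $w=dHw+Hdw$ by Lemma 2.1(a). With $G=G_0+H(S-Er_0)$, identity (4.2) gives

$$u-Er_0u=dGu+Gdu .$$

By Lemma 2.1(c), $Gu$ has zero pullback to $\partial\Omega$.

The map $\mu G$ is regular. For $\mu G_0$, extend each test form $\varphi_vq_i^v$ smoothly to $\mathbb R^n$ and change variables by $\Phi_{y,t}$. For the other term, $\mu H$ is bounded and local on continuous forms, while $S$ has a smooth kernel and $r_0$ is regular. Hence

$$r_2=r_0+d(\mu G)+(\mu G)d$$

is a regular cochain map, and

$$u-Er_2u=d(I-E\mu)Gu+(I-E\mu)Gdu .$$

Pair this identity with $q\in P_{m+1}\Lambda^k$ and integrate the first term by parts. There is no boundary term, and $d^*q$ is again a polynomial of degree at most $m+1$. Step 3 gives $(u-Er_2u,q)=0$. By density, this holds for all $u\in L^2$.

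Finally, set $r=r_1+r_2-r_2Er_1$. This is a regular cochain map with $rE=I$. The identity $I-Er=(I-Er_2)(I-Er_1)$ proves (4.1). ∎

### 4.2. Nested projections

We return to the original scale and write $Q_j=E_jr_j$, where $r_j$ is the map of Lemma 4.1 on $\mathcal T_j$.

**Theorem 4.1.** For large $N_0$ and $M$, the limits

$$P_ju=\lim_{J\to\infty}Q_jQ_{j+1}\cdots Q_Ju$$

exist for all $u\in L^2$ and define projections onto $V_j$. They commute with $d$ on $H_0(d)$, preserve moments against $P_{m+1}\Lambda^k$, and satisfy $P_jP_i=P_iP_j=P_j$ for $i\ge j$.

Each scaled DOF of $P_ju$ equals $(u,\eta)$ for a form $\eta\in C^{m+1}(\bar\Omega)$. This form is supported within distance $Ch_j$ of the corresponding simplex, and $|\eta|_{i,\Omega}\le Ch_j^{-n-i}$ for $i\le m+1$.

*Proof.* The adjoint $Q_j^*$ is local, reproduces $P_{m+1}\Lambda^k$ by (4.1), and maps bounded forms to smooth forms with the natural scaling. Taylor's formula along paths in $\bar\Omega$ gives

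$$|f-Q_j^*f|_{i,\Omega}\le C_0h_j^{m+2-i}|f|_{m+2,\Omega}\qquad(0\le i\le m+2),$$

with $C_0$ independent of $M$.

Take $M\ge2(1+C_0)$ and apply Lemma 3.2, with $A_j=Q_j^*$, to the test forms of $r_j$. The limits are the required forms $\eta$. Their supports grow by at most $C\sum_{i>j}h_i\le Ch_j$.

Every $Q_i$ with $i\ge j$ fixes $V_j$, commutes with $d$, and preserves moments. These properties pass to the limit. The relation $P_j=Q_j\cdots Q_{i-1}P_i$ gives $P_jP_i=P_j$, and $V_j\subset V_i$ gives $P_iP_j=P_j$. ∎

## 5. A family of wavelets

From now on $N_0$ and $M$ are fixed, and constants may depend on them. An index $\lambda$ has a level $|\lambda|\ge0$, and we put $h_\lambda=h_{|\lambda|}$.

**Theorem 5.1.** Let $\Omega\subset\mathbb R^n$ be a Lipschitz polyhedron, and let $m$ and $b$ be as in Section 2. There are index sets $\mathcal I^k=\mathcal A^k\sqcup\mathcal B^k\sqcup\mathcal H^k$, level-preserving bijections $\lambda\mapsto\lambda'$ from $\mathcal A^k$ onto $\mathcal B^{k+1}$, and biorthogonal $k$-forms $\psi_\lambda,\tilde\psi_\lambda\in C^{m+1}(\bar\Omega)$, $\lambda\in\mathcal I^k$, with the following properties.

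**(i) Locality.** Both forms are supported in a ball $B_\lambda$ of radius $Ch_\lambda$. The balls of each level have bounded overlap, and

$$|\psi_\lambda|_{i,\Omega}+|\tilde\psi_\lambda|_{i,\Omega}\le Ch_\lambda^{-n/2-i}\qquad(0\le i\le m+1).$$

**(ii) Diagonal form.** For $\lambda\in\mathcal A^k$,

$$d\psi_\lambda=h_\lambda^{-1}\psi_{\lambda'},\qquad d^*\tilde\psi_{\lambda'}=h_\lambda^{-1}\tilde\psi_\lambda .$$

Moreover $d\psi_\lambda=0$ for $\lambda\notin\mathcal A^k$, and $d^*\tilde\psi_\lambda=0$ for $\lambda\notin\mathcal B^k$. The set $\mathcal H^k$ has $\dim H^k(\bar\Omega,\partial\Omega)$ elements.

**(iii) Order.** The $\psi_\lambda$ with $|\lambda|\le j$ form a basis of $V_j^k$. They are therefore admissible, and their span has the approximation property (3.3) for admissible forms. For $|\lambda|\ge1$, the form $\psi_\lambda$ is orthogonal to $P_{m+1}\Lambda^k$.

**(iv) Stability.** For every integer $0\le s\le m$, the family $\{h_\lambda^s\psi_\lambda\}$ is a Riesz basis of $H^s_b\Lambda^k$, and $\{h_\lambda^s\tilde\psi_\lambda\}$ is a Riesz basis of $H^s\Lambda^k(\Omega)$.

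### 5.1. Construction

For $j\ge1$, let $K_j\subset X_j$ be the subcomplex of data whose induced DOFs on $\mathcal T_{j-1}$ vanish.

**Lemma 5.1.** The complex $K_j$ has a basis consisting of pairs $a_\lambda,\ h_jda_\lambda$. The basis vectors and their coordinate functionals are bounded in the scaled DOFs and supported in balls of radius $Ch_j$.

*Proof.* The vertex part of $K_j$ is the sum of the exact complexes $Y_v$ over the new vertices. In each of them, choose the $a_\lambda$ as a basis of a complement of $\ker d$.

The cochain part is, as a graded vector space, the direct sum of spaces $K(\sigma)$ over the simplices $\sigma\not\subset\partial\Omega$ of $\mathcal T_{j-1}$. Here $K(\sigma)$ consists of the cochains of the subdivided simplex $\sigma$, relative to $\partial\sigma$, whose oriented sum in the top degree is zero. With its own coboundary $d_\sigma$, the complex $K(\sigma)$ is exact. Indeed, the relative cohomology of $\sigma$ is one-dimensional and is detected by that sum.

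Choose the $a_\lambda$ as a basis of a complement of $\ker d_\sigma$. Then the pairs $a_\lambda,\ h_jd_\sigma a_\lambda$ form a basis of $K(\sigma)$. The difference $da_\lambda-d_\sigma a_\lambda$ lies in the sum of the spaces $K(\tau)$ with $\tau\supsetneq\sigma$.

Replacing $d_\sigma a_\lambda$ by $da_\lambda$ is thus a change of basis $I+L$, where $L$ is local and $L^{n+1}=0$. Its inverse is local as well. Only finitely many configurations occur, so the bounds are uniform. ∎

Put $a_{\lambda'}=h_jda_\lambda$. The first members of the pairs index $\mathcal A$, and the second members index $\mathcal B$. For every basis vector $a_\lambda$ of $K_j$, define

$$\psi_\lambda=h_j^{-n/2}(I-P_{j-1})E_ja_\lambda .\tag{5.1}$$

Both $P_{j-1}$ and $\Pi_{j-1}$ project $V_j$ onto $V_{j-1}$. Hence $I-P_{j-1}$ maps $E_jK_j=V_j\cap\ker\Pi_{j-1}$ bijectively onto $V_j\cap\ker P_{j-1}$, with inverse $I-\Pi_{j-1}$. We may therefore define $\tilde\psi_\lambda$ by

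$$(P_j-P_{j-1})u=\sum_{|\lambda|=j}(u,\tilde\psi_\lambda)\,\psi_\lambda .\tag{5.2}$$

Explicitly, $(u,\tilde\psi_\lambda)$ is $h_j^{n/2}$ times the $\lambda$-th coordinate of $D_j(I-\Pi_{j-1})P_ju\in K_j$.

On level $0$, split the finite-dimensional complex $V_0$ into pairs $\psi_\lambda,\ h_0d\psi_\lambda$ and representatives of its cohomology, which index $\mathcal H$. Define the duals by (5.2) with $P_{-1}=0$.

*Proof of Theorem 5.1(i)–(iii).* Biorthogonality follows from $P_iP_j=P_{\min(i,j)}$. Part (i) follows from Theorems 3.1 and 4.1 and Lemma 5.1. Part (iii) follows from (5.1) and the preservation of moments.

The primal relations in (ii) hold because $E_j$ and $P_{j-1}$ commute with $d$. For $u\in H_0(d)$, compare coefficients in $d(P_j-P_{j-1})u=(P_j-P_{j-1})du$. This gives

$$(du,\tilde\psi_{\lambda'})=h_\lambda^{-1}(u,\tilde\psi_\lambda)\quad(\lambda\in\mathcal A^k),\qquad(du,\tilde\psi_\kappa)=0\quad(\kappa\notin\mathcal B^{k+1}).\tag{5.3}$$

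These are the dual relations. ∎

### 5.2. Stability

For $|\lambda|=j\ge1$, choose a patch $U_\lambda$ of $\mathcal T_{j-1}$, with a fixed number of layers, that contains both supports. Let $\omega_\lambda$ be this patch with one more layer, and enlarge $B_\lambda$ to contain it. We call $\lambda$ *interior* if $|\lambda|\ge1$ and $B_\lambda\subset\Omega$. All other indices are *boundary* indices.

A form $q\in P_{m+1}\Lambda^k$ that is admissible on the boundary facets in $\omega_\lambda$ agrees on $U_\lambda$ with a member of $V_{j-1}$. For every such $q$,

$$(q,\tilde\psi_\lambda)=0 .\tag{5.4}$$

For interior indices, this holds for all $q\in P_{m+1}\Lambda^k$.

**Lemma 5.2.** Let $g_\lambda$ be supported in $B_\lambda$, with $|g_\lambda|\le Ch_\lambda^{-n/2}$. For interior $\lambda$, assume also that $|\nabla g_\lambda|\le Ch_\lambda^{-n/2-1}$ and $\int g_\lambda=0$. Then

$$\sum_\lambda|(f,g_\lambda)|^2\le C\|f\|_0^2,\qquad\Big\|\sum_\lambda c_\lambda g_\lambda\Big\|_0^2\le C\sum_\lambda|c_\lambda|^2 .$$

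*Proof.* The two inequalities are dual to each other, and we may treat the two types of indices separately.

Let $f_j$ be the sum of $c_\lambda g_\lambda$ over the interior indices of level $j$, and let $\gamma_j$ be the $\ell^2$ norm of these coefficients. For $i\le j$, the Poincaré inequality on the balls of level $j$ gives

$$|(f_i,f_j)|\le Ch_j\|\nabla f_i\|_0\,\gamma_j\le C(h_j/h_i)\,\gamma_i\gamma_j .$$

Summation proves the second inequality for the interior indices.

For a boundary index, choose a ball $B'_\lambda$ of radius $ch_\lambda$ near $B_\lambda$, at distance comparable to $h_\lambda$ from $\partial\Omega$. These balls have bounded overlap over all levels together. If $\mathcal M$ is the Hardy–Littlewood maximal operator, then

$$|(f,g_\lambda)|^2\le C\int_{B'_\lambda}(\mathcal Mf)^2 .$$

The $L^2$ bound for $\mathcal M$ proves the first inequality for the boundary indices. ∎

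*Proof of Theorem 5.1(iv).* Lemma 5.2 applies to $h_\lambda^{|\alpha|}\partial^\alpha\psi_\lambda$ and $h_\lambda^{|\alpha|}\partial^\alpha\tilde\psi_\lambda$ for $|\alpha|\le m$. When $\alpha=0$, the means vanish by (iii) and (5.4). Thus, for $0\le s\le m$,

$$\Big\|\sum c_\lambda h_\lambda^s\psi_\lambda\Big\|_s^2+\Big\|\sum c_\lambda h_\lambda^s\tilde\psi_\lambda\Big\|_s^2\le C\sum|c_\lambda|^2 .\tag{5.5}$$

In particular, $u\mapsto\sum(u,\tilde\psi_\lambda)\psi_\lambda$ is bounded on $L^2$. It is the identity on $\bigcup_jV_j$, which is dense by (3.3). Hence this operator and its adjoint are the identity. This proves the case $s=0$.

Let $1\le s\le m$. It remains to prove

$$\sum_\lambda h_\lambda^{-2s}|(u,\tilde\psi_\lambda)|^2\le C\|u\|_s^2\qquad(u\in H^s_b),\tag{5.6}$$

and the same bound with $\psi_\lambda$ for all $u\in H^s$. Together with (5.5), these bounds show that the $L^2$ expansions converge in $H^s$ with equivalent norms. Level $0$ is finite and can be ignored.

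For interior indices, (5.4) and the Bramble–Hilbert lemma give

$$\sum_{|\lambda|=j,\ \lambda\text{ interior}}|(u,\tilde\psi_\lambda)|^2\le C\inf_{f\in H^{m+1}}\Big(\|u-f\|_0^2+h_j^{2m+2}\|f\|_{m+1}^2\Big).$$

Multiply by $h_j^{-2s}$ and sum over $j$. The result is at most $C\|u\|_s^2$, since $H^s(\Omega)=(L^2,H^{m+1})_{s/(m+1),2}$. The same argument covers all the $\psi_\lambda$, whose moments vanish at the boundary too.

For a boundary index, rescale $\omega_\lambda$ to unit size. The patch is connected through facets and has one of finitely many shapes. So there is $q_0\in P_{s-1}\Lambda^k$ with

$$\|u-q_0\|_{W^{s,1}(\omega_\lambda)}\le C\|\nabla^su\|_{L^1(\omega_\lambda)} .$$

By the trace theorem, the amount by which $q_0$ violates the conditions defining $H^s_b$ on this patch has the same bound. A polynomial of degree less than $s$ that satisfies those conditions is admissible, since its higher derivatives are zero.

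By finite dimensionality, we can replace $q_0$ by a polynomial $q$ that is admissible on the boundary facets in $\omega_\lambda$ and obeys the same estimate. Using (5.4) and scaling back,

$$h_\lambda^{-s}|(u,\tilde\psi_\lambda)|\le Ch_\lambda^{-n/2}\int_{\omega_\lambda}|\nabla^su| .$$

The boundary case of Lemma 5.2 now proves (5.6). ∎

### 5.3. General Lipschitz domains

**Theorem 5.2.** Let $\Omega$ be any bounded Lipschitz domain and let $m\ge1$. There are biorthogonal systems $\psi_\lambda\in H_0^m\Lambda^k$ and $\tilde\psi_\lambda\in L^\infty\Lambda^k$, supported in balls of radius $Ch_\lambda$, that satisfy Theorem 5.1(ii). For every integer $0\le s\le m$, the family $\{h_\lambda^s\psi_\lambda\}$ is a Riesz basis of $H^s_0\Lambda^k(\Omega)$.

*Proof.* We construct a bi-Lipschitz map $\Psi$ from $\Omega$ onto a Lipschitz polyhedron, smooth in the interior, such that

$$|\nabla^i\Psi^{\pm1}|\le C_i\,\delta^{1-i}\qquad(i\ge1),\tag{5.7}$$

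where $\delta$ is the distance to the respective boundary.

The signed distance to $\partial\Omega$ increases at a uniform rate along the transversal field $\xi$ near $\partial\Omega$ (see [15] for such fields). Let $\Sigma$ be the zero set of a mollification of this distance. It bounds a smooth domain $\Omega_0$. The flow of $\xi$ gives a smooth collar $\Sigma\times(-\tau,\tau)$ in which $\Omega_0=\{t<0\}$ and $\Omega=\{t<f(x)\}$, with $f$ Lipschitz. Taking the mollification radius small ensures $|f|\le\tau/16$.

Let $f_\epsilon$ be a smooth average of $f$ on $\Sigma$ at scale $\epsilon$. Its derivatives of order $i\geq1$ in $(x,\epsilon)$ are $O(\epsilon^{1-i})$. Choose a cutoff $\chi$ equal to $1$ near $0$ and to $0$ near $-\tau$, with $|\chi'|\le4/\tau$. For small $\gamma>0$, consider the map

$$(x,t)\mapsto\big(x,\ t+\chi(t)f_{\gamma|t|}(x)\big),\qquad-\tau<t<0 .$$

The $t$-derivative of its last component lies in $[1/2,3/2]$. Extended by the identity, it maps $\Omega_0$ onto $\Omega$ and satisfies (5.7). This is the usual regularized flattening of a Lipschitz boundary.

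A sufficiently fine secant triangulation of $\Sigma$ is a small Lipschitz graph in the normal collar of $\Sigma$ [27, Chapter IV], and it bounds a Lipschitz polyhedron. The same construction maps $\Omega_0$ onto this polyhedron. Composition gives $\Psi$.

Hardy's inequality gives $\|\delta^{i-s}\nabla^iu\|_0\le C\|u\|_s$ on $H^s_0$ for $i\le s$. With (5.7), this shows that the pullback $\Psi^*$ is an isomorphism of the spaces $H^s_0\Lambda^k$. It commutes with $d$ and distorts supports by a bounded factor.

Apply Theorem 5.1 on the polyhedron with $b_0=\dots=b_n=m$. Transport the primal forms by $\Psi^*$ and the dual forms by its inverse adjoint. ∎

## 6. The Stokes and quad-curl problems

We identify vector fields with $(n-1)$-forms for the Stokes problem and with $1$-forms for the quad-curl problem.

**Theorem 6.1.** On every bounded Lipschitz domain in $\mathbb R^n$, the locally supported fields $\psi_\lambda$ with $\lambda\in\mathcal B^{n-1}\cup\mathcal H^{n-1}$ form a Riesz basis of

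$$\{\boldsymbol u\in H_0(\operatorname{div};\Omega):\ \nabla\cdot\boldsymbol u=0\}.$$

The scaled fields $h_\lambda\psi_\lambda$ form a Riesz basis of

$$\{\boldsymbol u\in\boldsymbol H_0^1(\Omega):\ \nabla\cdot\boldsymbol u=0\}.$$

On a polyhedron, we may take $b_{n-1}=b_n=1$. The fields of level at most $j$ then approximate every smooth divergence-free field that vanishes on $\partial\Omega$ with error $O(h_j^{m+1})$ in $H^1$.

*Proof.* By (5.3), a field in $H_0(d)$ is closed exactly when its coefficients on $\mathcal A^{n-1}$ vanish. Apply Theorem 5.1 or 5.2 with $s=0$ and $s=1$.

A smooth divergence-free field that vanishes on $\partial\Omega$ is admissible for the stated $b$. Its interpolant $\Pi_j\boldsymbol u$ is divergence-free, and (3.3) gives the estimate. ∎

Now let $n=2$ or $3$, and let $\Omega$ be a Lipschitz polyhedron. Take $b=(0,0,1)$ or $b=(0,0,1,1)$, respectively. On $H_0(\operatorname{curl}^2;\Omega)$, consider

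$$a(\boldsymbol u,\boldsymbol v)=\alpha\big((\nabla\times)^2\boldsymbol u,(\nabla\times)^2\boldsymbol v\big)+\beta(\nabla\times\boldsymbol u,\nabla\times\boldsymbol v)+(\boldsymbol u,\boldsymbol v),$$

with $\alpha>0$ and $\beta\ge0$. The problem in [17] is the case $n=2$, $\alpha=1$, $\beta=0$. Define weights by

$$w_\lambda^2=\begin{cases}1+\beta h_\lambda^{-2}+\alpha h_\lambda^{-4},&\lambda\in\mathcal A^1,\\ 1,&\lambda\notin\mathcal A^1.\end{cases}$$

**Theorem 6.2.** The family $\{\psi_\lambda/w_\lambda\}_{\lambda\in\mathcal I^1}$ is a Riesz basis of $H_0(\operatorname{curl}^2;\Omega)$ in the energy norm, with constants independent of $\alpha$ and $\beta$. The Galerkin matrices on $V_j^1$ in this basis therefore have condition numbers bounded independently of $j$, $\alpha$ and $\beta$. The Galerkin solutions converge, and the energy error is $O(h_j^m)$ when the solution is smooth.

*Proof.* We have

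$$H_0(\operatorname{curl}^2;\Omega)=\{u\in H_0(d):\ du\in H^1_0\},\qquad\|(\nabla\times)^2\boldsymbol u\|_0=\|\nabla du\|_0 .$$

In two dimensions this is immediate. In three dimensions, the zero extension of $\nabla\times\boldsymbol u$ has zero divergence and square-integrable curl. It therefore lies in $H^1(\mathbb R^3)$, and the norm identity follows by the Fourier transform.

Write $u_\lambda=(u,\tilde\psi_\lambda)$. By (5.3), Theorem 5.1(iv) and the Poincaré inequality,

$$\|u\|_0^2\simeq\sum_{\mathcal I^1}|u_\lambda|^2,\qquad\|du\|_0^2\simeq\sum_{\mathcal A^1}h_\lambda^{-2}|u_\lambda|^2,\qquad\|\nabla du\|_0^2\simeq\sum_{\mathcal A^1}h_\lambda^{-4}|u_\lambda|^2 .$$

Adding these equivalences with the weights $1$, $\beta$ and $\alpha$ proves the first claim. The remaining claims follow from Céa's lemma and (3.3). ∎

**Remark 6.1.** The stiffness matrix in the nodal basis of $V_j^1$ is sparse. By (5.1), the change from wavelet to nodal coordinates is a product of sparse maps of geometrically increasing size. Once these matrices are assembled, conjugate gradients reduce the error by any fixed factor in $O(\dim V_j^1)$ operations. Since the bases are Riesz bases, the condition number bound also holds on every subset of the wavelets, as adaptive wavelet methods require [6].

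## 7. Conclusion

We have shown that the de Rham complex of a bounded Lipschitz domain is diagonalized by locally supported biorthogonal wavelets, simultaneously in any prescribed finite range of Sobolev norms. On polyhedra, the wavelets come from nested finite element complexes of arbitrary smoothness and order. They give explicit stable bases for the kernels that govern the Stokes and quad-curl problems.

The result is an existence theorem. We have not estimated the refinement ratio $M$ or the Riesz constants, and the shape functions are limits of subdivision rather than piecewise polynomials. On non-polyhedral domains, we prove stability but not high-order approximation at the boundary. Dyadic constructions with small supports, and mixed boundary conditions, are left for future work.
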